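\documentclass[12pt]{article}

\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage{a4}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{Ex}{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F_2}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\tr}{tr}

\title{Non-integrability of the three-dimensional Ising model at generic temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
All finite-state transfer matrices commuting with that of the three-dimensional Ising model with helical boundary conditions are determined, for every temperature outside an explicit countable set. They are linear combinations of products of translations, the spin flip, and powers of the Ising transfer matrix itself. In particular, the tetrahedron equation in finite-dimensional spaces cannot provide this model with a nontrivial commuting family. The same holds in higher dimensions, and for the planar model in a generic magnetic field. The proof degenerates the model to a permutation-type operator and uses a cohomological vanishing theorem.
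\end{abstract}

\tableofcontents

\section{Introduction}

The Yang--Baxter equation, the tetrahedron equation~\cite{ZTE} and the higher $n$-simplex equations owe their place in statistical mechanics to one consequence: transfer matrices built from their solutions \emph{commute}~\cite{Bax,BS}. In this way the planar Ising model in zero field, solved by Onsager, becomes a member of a one-parameter commuting family.

Whether the same can be done for the \emph{three-dimensional} Ising model is a long-standing question~\cite{Tal2}. Korepanov, Sharygin and Talalaev~\cite{KST} obtained solutions of the tetrahedron equation by multiplying Hietarinta's permutation-type operators~\cite{Hie} by cocycles. With the combinatorics of~\cite{KST}, Talalaev~\cite{Tal1} found a vertex weight for the Ising model that obeys a \emph{twisted} tetrahedron equation. The existence of a commuting family was left open.

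A negative answer can mean the absence of different things:
\begin{itemize}\itemsep 0pt
 \item \emph{local conserved quantities}. Following Shiraishi~\cite{Shi}, Chiba~\cite{Chi1,Chi2} excluded these for the quantum Ising Hamiltonians, which are anisotropic limits of our models. These are the closest earlier results. They concern sums of operators with restricted support, and a transfer matrix is not such a sum,
 \item \emph{solutions of a local equation of prescribed shape}. See~\cite{OP} for a recent obstruction of this kind in the hard-square model,
 \item \emph{commuting transfer matrices} of any kind, with any finite number of auxiliary states and any complex weights, whether or not they are deformations of the given model.
\end{itemize}

\begin{rem}
Solvability can also be understood in terms of differential equations satisfied by the quantities of the model, see~\cite{LLQS}. That is a different question.
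\end{rem}

Here we give a negative answer of the third kind. \emph{Let $T$ be the transfer matrix of the cubic Ising model with helical boundary conditions, and let the hyperbolic tangent of the coupling be transcendental. Then a finite-state transfer matrix that commutes with~$T$ for all large lengths is a linear combination of products of translations, powers of~$T$, and the spin flip.} This is a case of Theorem~\ref{thm:main}, which also covers anisotropic models, higher dimensions, and the planar model in a field. We know of no earlier result of this kind for any of these models.

The transcendence allows us to move the temperature, by a field embedding, into a formal neighborhood of a complex point where conjugation by~$T$ is a permutation-type operator with signs. There the problem becomes algebra over~$\F$ and cohomology of~$\Z^2$. The method says nothing about the countably many remaining temperatures, and we do not know whether the critical one is among them. Nor do we treat infinite-dimensional auxiliary spaces, or operators that commute only on rectangular tori.

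The sections are arranged as follows:
\begin{itemize}\itemsep 0pt
 \item in Section~\ref{s:tm}, we define the transfer matrices and relate them to the tetrahedron equation,
 \item in Section~\ref{s:mod}, we attach modules over an algebra of local operators to them,
 \item in Section~\ref{s:perm}, we describe the permutation-type point and its invariant states,
 \item in Section~\ref{s:coh}, we prove the vanishing theorem,
 \item and in Section~\ref{s:main}, we prove the main theorem and give examples.
\end{itemize}

\section{Transfer matrices}\label{s:tm}

\subsection{Ising model on a helix}

Place spins at the sites $x\in\Z/N\Z$, and let $X_x,Z_x$ be the Pauli matrices. Fix a finite set~$J$ of positive integers with $\gcd J=1$, and put $m=\max J$. The \emph{Ising transfer matrix} is $T=DK$, where
\begin{equation}\label{T}
D=\prod_x\Bigl((1+t_*Z_x)\prod_{j\in J}(1+t_jZ_xZ_{x+j})\Bigr),\quad
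K=\prod_x\bigl(1+t_0+(1-t_0)X_x\bigr).
\end{equation}
The real numbers $t_0,t_j,t_*$ are the hyperbolic tangents of the interaction between layers, of the interactions within a layer, and of the field. We call them \emph{couplings}, and assume $0<t_0<1$, $0<|t_j|<1$ and $|t_*|<1$.

The set $J=\{1\}$ gives the square lattice. For $J=\{1,m\}$ with $m\ge2$, the layer is the quotient of~$\Z^2$ by the kernel of $(x_1,x_2)\mapsto x_1+mx_2 \bmod N$. This gives the cubic lattice with helical boundary conditions of the kind used in~\cite{KW}. Throughout, we exclude Onsager's case by assuming
\begin{equation}\label{notO}
|J|\ge 2\qquad\text{or}\qquad t_*\ne0 .
\end{equation}

\begin{dfn}
The couplings are \emph{generic} if the distinct nonzero numbers among them are algebraically independent over~$\mathbb Q$. In particular, some or all of them may coincide.
\end{dfn}

\begin{dfn}
Let $S$ be the cyclic shift and $F=\prod_xX_x$. The \emph{obvious symmetries} are the operators $S^jT^kF^\nu$ with $j,k\in\Z$ and $\nu\in\{0,1\}$ independent of~$N$, where $\nu=0$ if $t_*\neq0$.
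\end{dfn}

\subsection{General transfer matrices}

Put $W=\End\C^2$, so that an operator on a layer is a vector in~$W^{\otimes N}$.

\begin{dfn}
A \emph{tensor} on cells of $p$ sites is an element $B\in W^{\otimes p}\otimes\Mat_\chi$. Its \emph{coefficients} are the $\chi\times\chi$ matrices in its expansion in a basis of~$W^{\otimes p}$. Tensors are multiplied by taking the tensor product in the first factor and the matrix product in the second. The \emph{transfer matrix} of~$B$ is the sequence
\[
O_N(B)=\tr B^{N/p}\in W^{\otimes N},\qquad p\mid N .
\]
\end{dfn}

These sequences are also known as matrix product operators. A layer of any periodic vertex, face or spin model with finitely many states and finite range has this form on the helix: the matrix index lists the variables that cross a cut. So do $T^{\pm1}$ and products of transfer matrices.

\emph{Identities involving~$N$ are understood to hold for all sufficiently large multiples~$N$ of the cell size.}

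\subsection{Tetrahedron equation}

Consider the quantum tetrahedron equation with four arbitrary operators,
\begin{equation}\label{TE}
\Phi_{123}\Phi'_{145}\Psi_{246}\Psi'_{356}=\Psi'_{356}\Psi_{246}\Phi'_{145}\Phi_{123},
\end{equation}
in finite-dimensional spaces $V_1,\dots,V_6$, where $V_6=\C^2$. Take copies $4_1,\dots,4_m$ of~$V_4$ and $5_1,\dots,5_m$ of~$V_5$. Let $C$ and~$C'$ shift these two families cyclically, sending copy~$k$ to copy~$k+1$. The helical layers of the vertex models $\Psi$ and~$\Psi'$ are given by the tensors
\[
B_\Psi=\Psi_{24_16}C,\qquad B_{\Psi'}=\Psi'_{35_16}C'.
\]
The standard argument~\cite{BS}, with its usual assumption that a traced string of intertwiners is invertible, takes the following form.

\begin{lemma}\label{l:TE}
If \eqref{TE} holds and $\Theta=\tr_1(\Phi_{123}\Phi'_{14_15_1}\cdots\Phi'_{14_m5_m})$ is invertible, then $O_N(B_\Psi)$ and $O_N(B_{\Psi'})$ commute.
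\end{lemma}

\begin{proof}
Abbreviate $\Phi'_k=\Phi'_{14_k5_k}$, $\Psi=\Psi_{24_16}$ and $\Psi'=\Psi'_{35_16}$. By \eqref{TE} and the cyclicity of the trace,
\[
\Theta\Psi\Psi'=\Psi'\Psi\tr_1(\Phi\Phi'_2\cdots\Phi'_m\Phi'_1)=\Psi'\Psi\,CC'\Theta(CC')^{-1}.
\]
So $\Theta$ conjugates $\Psi\Psi'CC'$ into $\Psi'\Psi CC'$. These are the tensors of the two products of transfer matrices.
\end{proof}

\section{Local operators and their modules}\label{s:mod}

\subsection{The algebra of local operators}

Let $\cA$ be the union of the algebras $\End(W^{\otimes I})$ over finite intervals $I\subset\Z$. It is spanned by the maps
\[
\langle a,b\rangle\colon\; O\mapsto aOb,
\]
where $a,b$ are local spin operators. Each element of~$\cA$ acts on~$W^{\otimes N}$ for large~$N$. Adjoints refer to the Hilbert--Schmidt product on~$W$. Conjugating both $a$ and~$b$ by~$S$, or by~$T$, defines commuting automorphisms $s$ and~$\alpha$ of~$\cA$. They and their inverses displace supports by a bounded distance, and
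\begin{equation}\label{cov}
T(uO)T^{-1}=\alpha(u)(TOT^{-1}),\qquad u\in\cA .
\end{equation}

The coefficients of a tensor define a representation of a free algebra. We can therefore speak of irreducible tensors and of composition factors. Clearly, $O_N(B)$ is the sum of the transfer matrices of the composition factors of~$B$.

\begin{lemma}\label{l:perm}
Allow any complex couplings for which the factors in~\eqref{T} are invertible. If $O_N(B)$ commutes with~$T$, then conjugation by~$T$ permutes the transfer matrices of the nonzero composition factors of~$B$. If there is at least one such factor, then $O_N(B)\ne0$ for infinitely many~$N$.
\end{lemma}

\begin{proof}
Take finitely many non-isomorphic nonzero irreducible tensors. The free algebra maps onto the product of their matrix algebras. So does the ideal spanned by the words of length at least~$n$, because its image is an ideal that is nonzero in each factor. Hence their transfer matrices are linearly independent, even if finitely many~$N$ are ignored. Thus the transfer matrices with a given cell size form a free commutative monoid under addition. Conjugation by~$T$ is an automorphism of this monoid, and so permutes its basis.
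\end{proof}

\subsection{Normal tensors}

\begin{dfn}
A tensor~$B$ is \emph{normal} if the coefficients of~$B^\ell$ span $\Mat_\chi$ for some~$\ell$, and then for all larger~$\ell$.
\end{dfn}

For tensors $B,B'$ with the same cell size, let $\cM(B,B')$ be the direct limit of the spaces $W^{\otimes I}\otimes\Mat_{\chi\times\chi'}$ under the maps $\xi\mapsto B\xi B'$. Here the interval~$I$ grows by one cell on each side at every step. This limit is an $\cA$-module. The powers of~$B$ define a vector in $\cM(B,B)$. We denote its annihilator by~$\cJ(B)$. It is a left ideal, it kills~$O_N(B)$, and it is unchanged when $B$ is replaced by a power.

\begin{lemma}\label{l:simple}
{\rm(a)} If $B,B'$ are normal tensors over any field, then $\cM(B,B')$ is simple. In particular, $\cJ(B)$ is a maximal left ideal. Each vector of $\cM(B,B')$ is killed by the elements of~$\cJ(B)$ supported far enough to the left, and by those of~$\cJ(B')$ supported far enough to the right.

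{\rm(b)} For any~$B$, the module $\cM(B,B)$ has a finite filtration with quotients $\cM(B_i,B_j)$, where $B_i,B_j$ are nonzero composition factors of~$B$.
\end{lemma}

\begin{proof}
(a) If $\xi\neq0$ and $\ell$ is large, the coefficients of $B^\ell\xi B'^\ell$ span all $\chi\times\chi'$ matrices. So the maps in the direct limit are injective, and every tensor on the enlarged interval equals $u(B^\ell\xi B'^\ell)$ for some $u\in\cA$. An element supported far to the left or right acts only on the factor $B^\ell$ or~$B'^\ell$, which gives the last assertion.

(b) The construction is exact in each argument, and gives zero if an argument is a zero tensor.
\end{proof}

We use two standard facts about complex tensors, see \cite{FNW} and~\cite{PVWC}.
\begin{itemize}\itemsep 0pt
 \item[(F1)] If $B$ is nonzero and irreducible, there is a~$q$ such that $\tr B^n=0$ unless $q\mid n$, and $B^q$ is a direct sum of normal tensors.
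 \item[(F2)] If $B$ is normal and $O_N=O_N(B)$, then the limit
 \[
 \omega(u)=\lim_{N\to\infty}\frac{(O_N,uO_N)}{(O_N,O_N)}
 \]
 exists and is an $s^p$-invariant pure state on~$\cA$. Its connected two-point correlations decay exponentially, and $\omega(u^*u)=0$ exactly for $u\in\cJ(B)$.
\end{itemize}

\section{The permutation-type point}\label{s:perm}

\subsection{Pauli strings}

Set all nonzero couplings equal to $i=\sqrt{-1}$, and write $T_0,\alpha_0$ for the resulting $T,\alpha$. Every nontrivial factor in~\eqref{T} is now proportional to a unitary $(1\pm iP)/\sqrt2$, where $P$ is a \emph{Pauli string}, that is, a Hermitian product of Pauli matrices. Conjugation by~$T_0$ is therefore unitary and permutes the Pauli strings up to sign. Such maps are called Clifford cellular automata, and we use their polynomial description~\cite{SVW,GUWZ}.

Modulo scalars, the Pauli strings on~$\Z$ form a free module over $\F[z^{\pm1}]$ with basis $X,Z$, where $z$ is the shift. Conjugation by~$K$ sends $Z$ to $Z+X$ and fixes~$X$. Conjugation by~$D$ sends $X$ to $X+\theta Z$ and fixes~$Z$. Here
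\[
\theta=\theta_*+\sum_{j\in J}(z^j+z^{-j}),
\]
where $\theta_*=1$ if $t_*\ne0$, and $\theta_*=0$ otherwise. By~\eqref{notO}, \emph{$\theta$ has at least three terms}.

Let $\lambda$ denote conjugation by~$T_0$. Then $X=(1+\lambda^{-1})Z$ and $\lambda+\lambda^{-1}=\theta$. So the module is generated by~$Z$, and we identify it with the ring
\[
R=\F[z^{\pm1},\lambda]/(\lambda^2+\theta\lambda+1).
\]
The \emph{Pauli elements} of~$\cA$ are the Hermitian involutions $\pm\langle P,Q\rangle$, where $P,Q$ are Pauli strings. They span~$\cA$, and their classes modulo scalars form~$R^2$.

Fix $p\ge1$. Let $\Gamma\cong\Z^2$ be the group generated by $s^p$ and~$\alpha_0^p$, and put $y=z^p$. Let $\gamma_\pm\in\Gamma$ be the elements acting as $z^{pm}\lambda^{\pm p}$.

\begin{lemma}\label{l:R}
{\rm(a)} The ring $R$ is a domain, and the \emph{monomials} $z^j\lambda^k$ are distinct.

{\rm(b)} Let $E$ be the fraction field of~$R$, and $E_p=\F(y,\lambda^p)\subset E$. Then $E_p\otimes_{\F(y)}\F((y))$ is a product $E_+\times E_-$ of two local fields. As $k\to\infty$,
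\[
\gamma_+^{2^k}\to(1,0),\qquad \gamma_-^{2^k}\to(0,1).
\]

{\rm(c)} $\F(y,\lambda)=E$.
\end{lemma}

\begin{proof}
(a) A root of $\lambda^2+\theta\lambda+1$ in $\F(z)$ would be a unit of $\F[z^{\pm1}]$. Then $\theta=z^k+z^{-k}$, which is excluded. In $\F((z))$ there are two roots, of valuations $-m$ and~$m$. The two valuations $j\mp km$ of $z^j\lambda^k$ determine $j$ and~$k$.

(b) The algebra lies in $E\otimes_{\F(y)}\F((y))=\F((z))\times\F((z))$, so it is a field or a product of two fields. It is not a field, since a complete valuation extends uniquely, whereas the two valuations of~$\lambda^p$ differ. Each of~$\gamma_\pm$ is $1+O(z)$ in one factor and $O(z)$ in the other.

(c) Let $d$ be the degree of~$z$ over $\F(y,\theta)$. The minimal polynomial of~$z$ divides $x^p-z^p$. Its constant term is thus $z^d$ times a root of unity in~$\F(z)$, that is, $z^d$. Hence $\F(y,\theta)=\F(z^d)$, and $d$ divides $\gcd J=1$.
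\end{proof}

For $P,Q\in R^2$, put $(P|Q)=0$ if the corresponding elements commute, and $(P|Q)=1$ otherwise. Then
\[
(P|Q)_y=\sum_k(P|y^kQ)\,y^k\in\F[y^{\pm1}]
\]
is a nondegenerate form, sesquilinear with respect to $y\mapsto y^{-1}$. A $\Gamma$-invariant subgroup $H\subset R^2$ has the same orthogonal complement~$H^\perp$ for both forms, and $R^2/H^\perp$ is torsion-free over $\F[y^{\pm1}]$. Tensor products of such modules are taken over this ring.

\subsection{Invariant states}

The next proof rests on the spreading of strings under a linear automaton without gliders. This mechanism was used to prove convergence to equilibrium in~\cite{PY,GUWZ,KR}.

\begin{thm}\label{thm:stab}
Let $\omega$ be a pure $\Gamma$-invariant state on~$\cA$ with exponentially decaying correlations. Then $\omega$ is a \emph{stabilizer state}: there is a subgroup $H=H^\perp\subset R^2$ such that $\omega$ equals $\pm1$ on the Pauli elements with class in~$H$, and vanishes on the others.
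\end{thm}

\begin{proof}
Let $P,Q$ be Pauli elements with $\omega(P)\ne0$ and $q=\omega(Q)\ne0$. Let $A$ be the mean of $n$ distinct translates $s^{pk}Q$ that anticommute with~$P$. Then $2qP=-(A-q)P-P(A-q)$, so
\[
|q\,\omega(P)|^2\le\omega\bigl((A-q)^2\bigr)\le \mathrm{const}/n,
\]
with a constant independent of~$P$. The same applies to each~$\gamma P$. Hence the number of terms in $(\gamma P|Q)_y$ is bounded uniformly in $\gamma\in\Gamma$.

Let $H$ be generated by the classes with nonzero expectation. Finitely many such classes $Q_1,\dots,Q_d$ generate it over $\F[y^{\pm1}]$. The functionals $(\,\cdot\,|Q_j)_y$ embed the $E_p$-vector space $\Sigma=(R^2/H^\perp)\otimes\F(y)$ into~$\F(y)^d$. By Lemma~\ref{l:R}(b),
\[
\Sigma\otimes\F((y))=\Sigma_+\oplus\Sigma_-,\qquad \Sigma_\pm=\Sigma\otimes_{E_p}E_\pm,
\]
and $\Sigma$ projects injectively to each summand.

If $\omega(P)\neq0$, the images of $\gamma_+^{2^k}P$ converge to the component $P_+\in\Sigma_+$. They have boundedly many terms, so $P_+$ has finitely many terms, and therefore $P_+\in\Sigma$. Its projection to~$\Sigma_-$ is zero. Hence $P_+=0$, and then $P=0$ in~$\Sigma$. This proves $H\subset H^\perp$.

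Conversely, let $Q$ have its class in~$H^\perp$. Checking on Pauli elements gives $\omega(QuQ)=\omega(u)$ for all~$u$. Since $\omega$ is pure, its cyclic vector is an eigenvector of~$Q$. So $\omega(Q)=\pm1$, and $H^\perp\subset H$.
\end{proof}

For such a state, let $L$ be the group of Pauli elements with expectation~$+1$. It is isomorphic to~$H$, and so is a free $\F[y^{\pm1}]$-module of finite rank. Let $\Omega$ be the cyclic vector and $\cF=\cA\Omega$. The vectors $Q\Omega$, with $Q$ running over representatives of $R^2/H$, are eigenvectors of~$L$ with distinct characters, and they form a basis of~$\cF$. It follows that $\cF$ is simple, and that the annihilator of~$\Omega$ is the left ideal generated by the elements $1-P$, $P\in L$.

\begin{lemma}\label{l:free}
Let $L_0\subset L$ be a $\Gamma$-invariant subgroup. Let $\sigma\ne1$ be a character of~$L_0$ that is trivial on all elements supported far enough to the left. Then no $\gamma\ne1$ in~$\Gamma$ fixes~$\sigma$.
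\end{lemma}

\begin{proof}
The character extends continuously to $L_0\otimes\F((y^{-1}))$. This is a vector space over~$E_p$, so $\gamma-1$ acts on it invertibly.
\end{proof}

\section{Cohomology of local excitations}\label{s:coh}

Fix finitely many distinct $\Gamma$-invariant stabilizer states~$\omega_e$. Let $L_e$, $\Omega_e$, $\cF_e$ be as above. Let $\cJ_e$ be the annihilator of~$\Omega_e$, and put $\cJ=\bigcap_e\cJ_e$.

For $e\ne e'$, take $P\in L_e\setminus L_{e'}$. Its distant translates under~$s^p$ fix any given vector of~$\cF_e$, but they do not fix~$\Omega_{e'}$. So the simple modules~$\cF_e$ are pairwise non-isomorphic. Consequently $\cA/\cJ=\bigoplus_e\cF_e$, and there are $\pi_e\in\cA$ with
\[
1-\pi_e\in\cJ_e,\qquad \pi_e\in\cJ_{e'}\quad(e'\ne e).
\]
The translates $\pi_e^{(k)}=s^{pk}\pi_e$ have the same properties.

\begin{dfn}
An $\cA$-module has \emph{type} $(e,e')$ if each of its vectors is killed by the elements of~$\cJ_e$ supported far enough to the left, and by those of~$\cJ_{e'}$ supported far enough to the right. A module is \emph{equivariant} if $\Gamma$ acts on it so that $\gamma(u\xi)=\gamma(u)\gamma(\xi)$.
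\end{dfn}

\subsection{Different states on the two sides}

\begin{lemma}\label{l:H1}
If $\cN$ is an equivariant module of type $(e,e')$ with $e\ne e'$, then $H^1(\Gamma,\cN)=0$.
\end{lemma}

\begin{proof}
The functor $H^1(\Z^2,\cdot)$ is computed by a Koszul complex. It commutes with direct limits and vanishes on free $\C[\Z^2]$-modules.

Put $L=L_e$, $L'=L_{e'}$ and $L_0=\{P\in L: P\in L'\text{ or }-P\in L'\}$. On a given vector, the elements of~$L_0$ far to the left act trivially, and those far to the right act by signs. Together they generate a subgroup of finite index. So $\cN$ is a direct sum of eigenspaces of~$L_0$, with characters that are trivial far to the left. By Lemma~\ref{l:free}, the nontrivial characters contribute a free $\C[\Gamma]$-module.

It remains to treat the space~$\cN^0$ fixed by~$L_0$, which we may assume nonzero. Then the above signs are all~$+1$ by periodicity, so $L_0=L\cap L'$. The groups $L/L_0$ and $L'/L_0$ act on~$\cN^0$. Since the images of $L$ and~$L'$ in~$R^2$ equal their orthogonal complements, these quotients are torsion-free and are paired nondegenerately by $(\,\cdot\,|\,\cdot\,)_y$. They are nonzero because $L\ne L'$. Hence
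\[
Y=(L'/L_0)\otimes\F((y))\quad\text{and}\quad Y^\vee=(L/L_0)\otimes\F((y^{-1}))
\]
are nonzero Pontryagin dual groups. By the definition of type, the actions extend to $Y$ and~$Y^\vee$ with open stabilizers. Their commutator is the duality pairing.

The Stone--von Neumann theorem now gives
\[
\cN^0=\cS(Y)\otimes U,
\]
where $\cS(Y)$ is the space of locally constant compactly supported functions and $U$ is the space of intertwiners from $\cS(Y)$ to~$\cN^0$. (In this setting the theorem is elementary. The twisted convolution algebra of $Y\times Y^\vee$ is the union of the full matrix algebras acting on functions on $C'/C$, over compact open subgroups $C\subset C'\subset Y$.) The group~$\Gamma$ acts diagonally: on~$\cS(Y)$ by linear substitutions, and on~$U$ by conjugation.

By Lemma~\ref{l:R}(b), $Y=Y_+\oplus Y_-$, where $Y_\pm$ is a nonzero vector space over~$E_\pm$. Let $\cS_k^\pm\subset\cS(Y_\pm)$ consist of the functions fixed by~$\gamma_\pm^{2^k}$. As $\gamma_\pm^{2^k}\to1$ in~$E_\pm$, the space $\cS(Y)$ is the increasing union of the $\Gamma$-modules $\cS_k^+\otimes\cS_k^-$.

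On such a module, $\gamma_-^{2^k}$ acts only on the first factor and $\gamma_+^{2^k}$ only on the second, each through a contraction of the argument. A contraction preserves no nonempty compact open set, so it has no eigenfunctions. Each factor is therefore torsion-free over the ring of Laurent polynomials in its contraction, and so is a union of free modules. Thus $\cS_k^+\otimes\cS_k^-$ is a union of free modules over the group ring of $\Gamma_k=\langle\gamma_+^{2^k},\gamma_-^{2^k}\rangle$. The same holds after tensoring with~$U$. So $H^1(\Gamma_k,\cdot)$ vanishes on $\cS_k^+\otimes\cS_k^-\otimes U$. Since $\Gamma_k$ has finite index in~$\Gamma$, so does $H^1(\Gamma,\cdot)$. Taking the union over~$k$ finishes the proof.
\end{proof}

\subsection{The same state on both sides}

Let $\cN$ have type $(e,e)$. As above, it is a direct sum of eigenspaces~$\cN_\sigma$ of~$L_e$, where the characters~$\sigma$ are trivial far to the left and far to the right. Call an $s^p$-orbit of such characters $\sigma\neq1$ a \emph{row}. By Lemma~\ref{l:free}, the group generated by~$\alpha_0^p$ permutes the rows freely.

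\begin{lemma}\label{l:w}
For every $\cA$-linear map $\varphi\colon\cJ_e\to\cN$ there is a unique formal sum $w=\sum_{\sigma\ne1}w_\sigma$, $w_\sigma\in\cN_\sigma$, such that
\[
\varphi(1-P)=(1-P)w\qquad\text{for all }P\in L_e .
\]
All but finitely many rows contain a~$\sigma$ with $w_\sigma=0$.
\end{lemma}

We call $w$ the \emph{potential} of~$\varphi$.

\begin{proof}
We have $(1+P)\varphi(1-P)=0$ and $(1-Q)\varphi(1-P)=(1-P)\varphi(1-Q)$. So we can, and must, put $w_\sigma=\frac12\varphi(1-P)_\sigma$ for any~$P$ with $\sigma(P)=-1$. Let $P_1,\dots,P_d$ be a basis of~$L_e$ over $\F[y^{\pm1}]$. Every row contains a~$\sigma$ with $\sigma(P_j)=-1$ for some~$j$, whereas the vectors $\varphi(1-P_j)$ have only finitely many nonzero components.
\end{proof}

\subsection{The vanishing theorem}

\begin{thm}\label{thm:van}
Let $\cN$ be an equivariant $\cA$-module of finite length, each of whose composition factors has a type. Then every $\Gamma$-equivariant $\cA$-linear map $f\colon\cJ\to\cN$ is zero.
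\end{thm}

\begin{proof}
If $f\ne0$, its image has a nonzero maximal semisimple quotient. This quotient is equivariant, and it is a direct sum of $\Gamma$-invariant submodules, one for each type. So we may assume that $\cN$ has a type $(e,e')$. Put $\pi=\pi_{e'}$, and note that $\gamma\pi-\pi\in\cJ$ for all $\gamma\in\Gamma$. Fix $u\in\cJ$.

\emph{Case $e\neq e'$.} By Lemma~\ref{l:H1}, the cocycle $\gamma\mapsto f(\gamma\pi-\pi)$ equals $\gamma\eta-\eta$ for some $\eta\in\cN$. For large~$k$, the elements $\pi^{(\pm k)}$ commute with~$u$, and
\[
f(u)=(\pi^{(k)}-\pi^{(-k)})f(u)=u\,f(\pi^{(k)}-\pi^{(-k)})=u\,(s^{pk}\eta-s^{-pk}\eta)=0 .
\]
The first and last equalities follow from the definition of type.

\emph{Case $e=e'$.} For $v\in\cJ_e$ we have $v\pi\in\cJ$. Let $w$ be the potential of the map $\varphi(v)=f(v\pi)$. Since
\[
\gamma\varphi(\gamma^{-1}v)=\varphi(v)+vf(\gamma\pi-\pi),
\]
the sum $\gamma w-w$ is finite for each $\gamma\in\Gamma$. Taking $\gamma=s^p$ and using Lemma~\ref{l:w}, we see that $w$ vanishes on all but finitely many rows. Now take $\gamma=\alpha_0^{pn}$, with $n$ so large that $w$ and~$\gamma w$ occupy different rows. This shows that $w$ is a finite sum, that is, $w\in\cN$. The elements $1-P$ generate~$\cJ_e$, so $f(v\pi)=vw$ for all $v\in\cJ_e$. For large~$k$ we get
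\[
f(u)=\pi^{(k)}f(u)=f(u\pi^{(k)})=u\,s^{pk}w=0 .\qedhere
\]
\end{proof}

\section{Transfer matrices commuting with the Ising one}\label{s:main}

\begin{thm}\label{thm:main}
Assume \eqref{notO}, and let the couplings be generic. Let $B$ be any complex tensor such that $O_N(B)$ commutes with~$T$ for all large~$N$. Then there is a finite set of obvious symmetries whose span contains $O_N(B)$ for all large~$N$.
\end{thm}

The proof occupies Subsections \ref{ss:red}--\ref{ss:end}.

\subsection{Passing to the permutation-type point}\label{ss:red}

Both $D$ and~$K$ are positive definite. So $T$ is diagonalizable with positive eigenvalues, and an operator commuting with a nonzero power of~$T$ commutes with~$T$. By Lemma~\ref{l:perm}, the transfer matrix of each composition factor of~$B$ commutes with~$T$. Apply (F1) and repeat this argument. We may thus assume that \emph{$B$ is normal}. We will show that $O_N=O_N(B)$ is proportional to one obvious symmetry.

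The hypothesis and this conclusion are unaffected by field embeddings. Complete the distinct nonzero couplings to a transcendence basis of the field generated by the couplings and the entries of~$B$. Assign algebraically independent complex numbers~$c$ to the elements of this basis. Send each coupling in the basis to $i+c\varepsilon$, and each other basis element to its number~$c$. The images are algebraically independent over~$\mathbb Q$, as one sees by setting $\varepsilon=1$. By Puiseux's theorem, this map extends to an embedding of our field into $\C((\delta))$, where $\delta^r=\varepsilon$ for some~$r$. From now on, the nonzero couplings have the form
\begin{equation}\label{eps}
i+c\,\varepsilon,\qquad c\ne0 .
\end{equation}
Put $\Lambda=\C[[\delta]]$. The factors in~\eqref{T} are invertible over~$\Lambda$.

The traces of all words in the coefficients of~$B$ are polynomials over~$\mathbb Q$ in the traces of finitely many nonempty words~\cite{Pro}. Increase~$r$ and multiply $B$ by a power of~$\delta$, so that the latter traces lie in~$\Lambda$ and one of them is a unit. Words span $\Mat_\chi$, and the trace form is nondegenerate. So the $\Lambda$-algebra generated by the coefficients is a finitely generated $\Lambda$-module, and it preserves a lattice. After a change of basis, $B$ has entries in~$\Lambda$, and its reduction~$\bar B$ modulo~$\delta$ has a nonzero composition factor.

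Replace $B$ by a power, thereby increasing the cell size~$p$. By~(F1), we can make all nonzero composition factors of~$\bar B$ normal. Let $\omega_e$ be the distinct states attached to them by~(F2). Since $O_N(\bar B)$ commutes with~$T_0$, Lemma~\ref{l:perm} shows that $\alpha_0$ permutes these states, and that
\begin{equation}\label{unit}
O_N\not\equiv0 \pmod\delta\qquad\text{for infinitely many }N .
\end{equation}
Increase~$p$ again, so that each~$\omega_e$ is $\Gamma$-invariant. By Theorem~\ref{thm:stab}, they are stabilizer states, and we adopt the notation of Section~\ref{s:coh}.

For $n\ge1$ define
\[
\cM_n=(\cA\otimes\Lambda)\big/\{u:\ uO_N\equiv0 \bmod\delta^n\text{ for all large }N\},
\]
and let $\psi$ be the class of~$1$. By~\eqref{cov}, $s^p$ and~$\alpha$ act on~$\cM_n$ and fix~$\psi$. The module~$\cM_n$ is a subquotient of $\cM(B,B)$ formed over $\Lambda/\delta^n$. The latter has a filtration with $n$ quotients $\cM(\bar B,\bar B)$. By Lemma~\ref{l:simple}, $\cM_n$ has finite length over~$\cA$, and each composition factor has a type. Theorem~\ref{thm:van}, applied to the map $u\mapsto u\psi$ into $\cM_n/\delta\cM_n$, gives:
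\begin{equation}\label{top}
\cM_n/\delta\cM_n\ \text{ is a quotient of }\ \cA/\cJ=\textstyle\bigoplus_e\cF_e .
\end{equation}

\subsection{Only one state survives}

The following argument is similar in spirit to Ribet's lemma~\cite{Rib} on reductions of irreducible representations.

\begin{lemma}\label{l:one}
There is only one state~$\omega_e$.
\end{lemma}

\begin{proof}
As $B$ is normal, there are $\ell$ and~$d$ such that the $\Lambda$-span of the coefficients of~$B^\ell$ contains $\delta^d\Mat_\chi(\Lambda)$. Put $n=2d+1$, and suppose that there are two states $e\ne e'$.

By~\eqref{top}, for every $\xi\in\cM_n$ we have $\pi_e^{(-k)}\pi_{e'}^{(k)}\xi\in\delta\cM_n$ once $k$ is large. Apply this $n$ times, starting with~$\psi$. We obtain a product~$u_-$ of translates of~$\pi_e$ and a product~$u_+$ of translates of~$\pi_{e'}$, with at least $\ell$ whole cells between their supports, such that $u_-u_+O_N\equiv0\bmod\delta^n$. For a large~$N$, write
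\[
u_-u_+O_N=\tr(\xi_-B^\ell\xi_+B^\ell),\qquad \xi_\pm=u_\pm B^{n_\pm}.
\]
Applying linear functionals to the two factors~$B^\ell$, we get $\tr(\xi_-A\xi_+A')\equiv0\bmod\delta$ for all matrix units $A,A'$. So one of~$\xi_\pm$ vanishes modulo~$\delta$.

On the other hand, let $B_e$ be a normal factor of~$\bar B$ with state~$\omega_e$. The reduction of~$\xi_-$ has the diagonal block $u_-B_e^{n_-}=B_e^{n_-}\neq0$. The same holds for~$\xi_+$, a contradiction.
\end{proof}

We drop the index~$e$. The state~$\omega$ is now invariant under~$\alpha_0$ itself. By Lemma~\ref{l:R}(c), $H\otimes\F(y)$ is an $E$-subspace of~$E^2$. It is a line, because $H=H^\perp$. It is not a coordinate axis, because Pauli strings do not all commute. Therefore
\begin{equation}\label{beta}
H=\{(P,Q)\in R^2:\ P=\beta Q\}\qquad\text{for some }\beta\in E^\times .
\end{equation}

By \eqref{top} and~\eqref{unit}, each $\delta^k\cM_n/\delta^{k+1}\cM_n$ with $k<n$ is a nonzero quotient of the simple module~$\cF$. So $\cM_n$ has length~$n$, and
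\begin{equation}\label{ker}
\ker(\cM_{n+1}\to\cM_n)=\delta^n\cM_{n+1}\cong\cF,\qquad \delta^nu\psi\leftrightarrow u\Omega .
\end{equation}

\begin{lemma}\label{l:rigid}
Let $\cK\subset\cA\otimes\Lambda$ be an $s^p$-invariant left ideal with reduction~$\cJ$, such that $\delta u\in\cK$ implies $u\in\cK$. If $\cK$ is $\alpha$-invariant modulo~$\delta^n$, then $\cK\psi=0$ in~$\cM_n$.
\end{lemma}

\begin{proof}
We have $\cK\psi=0$ in~$\cM_1$. Suppose that this holds in~$\cM_k$, with $k<n$. By~\eqref{ker}, the map $u\mapsto u\psi\in\cM_{k+1}$ induces an equivariant $\cA$-linear map $\cJ=\cK/\delta\cK\to\cF$. It vanishes by Theorem~\ref{thm:van}.
\end{proof}

\subsection{The first-order obstruction}

By a \emph{bond} we mean a conjugate, under some $S^aT_0^b$, of one of the strings
\[
Z_0Z_j\ \ (j\in J),\qquad X_0,\qquad Z_0\ \ (\text{only if }t_*\ne0).
\]
The string from this list is the \emph{kind} of the bond. Up to monomials, the classes of these strings in~$R$ are $1+z^j$, $1+\lambda$ and~$1$. Their norms from~$E$ to~$\F(z)$ are
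\begin{equation}\label{norms}
1+z^{2j},\qquad\theta,\qquad1 .
\end{equation}
Since $\theta$ has at least three terms, no ratio of two of these norms is a power of~$z$. In particular, distinct bonds have distinct classes.

\begin{lemma}\label{l:obs}
There are numbers $c_v\ne0$, depending only on the kind of the bond~$v$, such that
\begin{equation}\label{obs}
\sum_{\text{\rm bonds }v}c_v\bigl(\langle v,1\rangle-\langle1,v\rangle\bigr)\Omega=0
\end{equation}
in each eigenspace of~$L$.
\end{lemma}

By~\eqref{beta}, no term lies in the eigenspace of the trivial character. Every other eigenspace contains at most one vector $\langle v,1\rangle\Omega$ and at most one vector $\langle1,v\rangle\Omega$.

\begin{proof}
At $t=i$, the logarithmic derivatives of $1+tP$ and of $1+t+(1-t)X$ are $P/2$ and $iX/2$, up to additive constants. By~\eqref{eps}, up to a scalar factor,
\[
T\equiv(1+\varepsilon V)T_0\pmod{\varepsilon^2},\qquad V=\sum c_vv .
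\]
Here $v$ runs over the translates of $Z_0Z_j$, of $T_0X_0T_0^{-1}$ and, if there is a field, of~$Z_0$. The $c_v$ are nonzero and depend only on the kind. With the formal sum $\mathbf V=\langle V,1\rangle-\langle1,V\rangle$, we have $\alpha(u)\equiv\alpha_0(u)+\varepsilon[\mathbf V,\alpha_0(u)]$ modulo~$\varepsilon^2$.

Lemma~\ref{l:rigid} applies to $\cK=\cJ\otimes\Lambda$ with $n=r$. So, for $u\in\cJ$, the vector $u\psi\in\cM_{r+1}$ corresponds under~\eqref{ker} to some $\varphi(u)\in\cF$. The map $\varphi$ is $\cA$-linear and commutes with~$s^p$. Applying $\alpha$ to~$u\psi$ and using $\alpha_0(u)\Omega=0$, we get
\[
\varphi(\alpha_0u)-\alpha_0\varphi(u)=\alpha_0(u)\mathbf V\Omega .
\]
The potential~$w$ of~$\varphi$ therefore satisfies
\[
s^pw=w,\qquad w-\alpha_0w=\mathbf V\Omega .
\]
By the first equality and Lemma~\ref{l:w}, $w$ occupies finitely many rows. Apply $\alpha_0^k$ to the second equality and sum over $k\in\Z$. On each row, the left-hand side is a finite telescoping sum, equal to zero. The right-hand side is the sum in~\eqref{obs}.
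\end{proof}

\begin{lemma}\label{l:g}
There is an obvious symmetry~$g$ whose value~$g_0$ at $\varepsilon=0$ has annihilator~$\cJ$.
\end{lemma}

\begin{proof}
In~\eqref{obs}, each $\langle1,v\rangle\Omega$ must cancel against some $\langle v',1\rangle\Omega$. Then $(v',v)\in H$. So multiplication by~$\beta$ maps the set of classes of bonds into itself. This set is finite modulo monomials, and hence a positive power of~$\beta$ is a monomial. The norm of~$\beta$ is then a power of~$z$. By~\eqref{norms}, $\beta$ preserves the kind of a bond, which means that $\beta=z^j\lambda^k$.

Put $h=S^jT_0^k$. For a Pauli string~$Q$, the element $\hat Q=\langle hQh^{-1},Q\rangle$ depends only on the class of~$Q$, multiplicatively. By~\eqref{beta}, there is a character $\eta\colon R\to\{\pm1\}$ such that $L=\{\eta(Q)\hat Q\}$. Since $v$ and $hvh^{-1}$ have the same kind, the cancellation in~\eqref{obs} says that $\eta(v)=1$ for every bond. As $\gcd J=1$, it follows that $\eta$ has the same value $(-1)^\nu$ on all monomials, with $\nu=0$ if there is a field.

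In zero field, $F$ commutes with $S$ and~$T_0$, so it anticommutes with every string whose class is a monomial. Monomials span~$R$. Hence, in all cases, $g_0=hF^\nu$ satisfies
\[
\hat Qg_0=hQF^\nu Q=\eta(Q)g_0 .
\]
So $L$ fixes~$g_0$. The annihilator of~$g_0$ thus contains the maximal left ideal~$\cJ$, and equals it.
\end{proof}

\subsection{End of the proof}\label{ss:end}

Let $\cK\subset\cA\otimes\Lambda$ be the annihilator of~$g$. It is the kernel of the map $\langle a,b\rangle\mapsto a\,gbg^{-1}$ onto the local spin operators over~$\Lambda$. Since these form a free $\Lambda$-module, $\delta u\in\cK$ implies $u\in\cK$, and the reduction of~$\cK$ is the annihilator~$\cJ$ of~$g_0$. The ideal~$\cK$ is invariant under $s$ and~$\alpha$. By Lemma~\ref{l:rigid}, applied for every~$n$, it lies in
\[
\{u\in\cA\otimes\C((\delta)):\ uO_N\to0\ \text{ $\delta$-adically as }N\to\infty\}.
\]
This is a left ideal, and it is proper by~\eqref{unit}. It contains $\cJ(B)$, which is maximal by Lemma~\ref{l:simple}. So the two coincide, and $\cK\subset\cJ(B)$.

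Recall that $\cJ(B)$ did not change when we enlarged the cell. Hence $\cK$ kills~$O_N$ exactly, for all large multiples~$N$ of the original cell size of the normal tensor. Take the elements $\langle gag^{-1},1\rangle-\langle1,a\rangle$ of~$\cK$ with $a=X_x$ or~$Z_x$, where $x$ runs over one cell, and use periodicity. They show that $g^{-1}O_N$ commutes with all $X_x$ and~$Z_x$. So it is a scalar, and Theorem~\ref{thm:main} is proved.\qed

\medskip

Together with Lemma~\ref{l:TE}, the theorem gives the following.

\begin{cor}
Let $\Psi$ be any vertex weight whose helical layer, for some $m\geq2$, is the transfer matrix of the cubic Ising model with generic couplings. For every solution of the tetrahedron equation~\eqref{TE} with this~$\Psi$ and invertible~$\Theta$, the helical transfer matrix of~$\Psi'$ is a linear combination of obvious symmetries.
\end{cor}

There is no bound here on the dimensions of $V_1,\dots,V_5$, and $\Phi,\Phi',\Psi'$ may depend on spectral parameters in any way.

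\subsection{Examples}

\begin{Ex}
Take the isotropic cubic model in zero field at inverse temperature~$\kappa$, so that $J=\{1,m\}$ and $t_0=t_1=t_m=\tanh\kappa$. Theorem~\ref{thm:main} applies for all $m\ge2$ whenever $e^\kappa$ is transcendental. By Lindemann's theorem, this includes every rational $\kappa>0$. The sets $J=\{1,m,\dots,m^{n-2}\}$ give the same result in every dimension $n\ge3$.
\end{Ex}

\begin{Ex}
Take $J=\{1\}$ and $t_0=t_1$, with $t_0$ and~$t_*$ algebraically independent. This is the isotropic square lattice in a field, with ordinary periodic boundary conditions. Every finite-state row transfer matrix commuting with it is a linear combination of the operators~$S^jT^k$. In particular, no Yang--Baxter relation with an invertible finite-dimensional $R$-matrix produces any other.
\end{Ex}

\begin{Ex}
For $J=\{1\}$ and $t_*=0$, the conclusion of Theorem~\ref{thm:main} is false, since Onsager's model does belong to a commuting family~\cite{Bax}. So condition~\eqref{notO} is sharp. The proof detects this case twice. First, $\lambda^2+\theta\lambda+1=(\lambda+z)(\lambda+z^{-1})$ factors, which reflects the two free fermion modes. Second, $\theta=z^{-1}(1+z^2)$, so two of the norms~\eqref{norms} agree up to a power of~$z$, which reflects the Kramers--Wannier duality.
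\end{Ex}

Whether Theorem~\ref{thm:main} holds for the isotropic cubic model when $\tanh\kappa$ is algebraic remains open.

\end{document}
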